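\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}

\title{On simultaneous non-vanishing of quadratic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

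\begin{document}
\maketitle

\begin{abstract}
Let $f_1,\dots,f_r$ be Hilbert newforms of parallel even weights, trivial character and root number $1$ over a totally real field. We prove that
$$L(\tfrac12,f_1\otimes\chi)\cdots L(\tfrac12,f_r\otimes\chi)\neq0$$
for infinitely many quadratic characters $\chi$, provided that there is one good odd prime at which the Hecke eigenvalues of all the $f_i$ are odd. The number $r$ is arbitrary. Under a further condition of the same kind, $\chi$ can be taken from a prescribed subfield.
\end{abstract}

\section{Introduction}

A basic question about automorphic $L$-functions is whether a product
\begin{equation}\label{prod}
L(\tfrac12,f_1\otimes\chi)\cdots L(\tfrac12,f_r\otimes\chi)
\end{equation}
is non-zero for some quadratic character $\chi$. Here $f_1,\dots,f_r$ are newforms over a totally real field $K$. By a newform we mean a holomorphic cuspidal Hilbert newform of parallel weight; unless stated otherwise, the weight is even and the central character is trivial. A necessary condition is that some twist makes all $r$ root numbers equal to $1$. After this twist we may assume that the $f_i$ themselves have root number $1$. One expects that there is no other obstruction.

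For $r=1$ this was proved by Waldspurger \cite{W91}. Analytic proofs, in varying generality, were given by Bump, Friedberg and Hoffstein \cite{BFH}, M.~R.~Murty and V.~K.~Murty \cite{MM}, and Friedberg and Hoffstein \cite{FH}. In 1998, Ono and Skinner \cite{OS} showed for $K=\Q$ that
$$\#\{\chi:\ \mathrm{cond}\,\chi\leq X,\ L(\tfrac12,f\otimes\chi)\neq0\}\gg\frac{X}{\log X}.$$
They multiply a form of half-integral weight by a theta series congruent to $1$ modulo $2$, and study the product through Galois representations.

The problem is much harder for $r\geq2$. The method of moments has reached products of two factors. Li \cite{Li} evaluated the second moment for one form, and mixed moments of two forms are studied in \cite{Zhou,Huang,Mixed}; see also the earlier work of Munshi \cite{Munshi}. For elliptic curves over $\Q$, any $r$ is covered by Goldfeld's conjecture (cf.\ Diaconu \cite{Diaconu}). In 2026 the even case of that conjecture was deduced from Smith's theorem \cite{Smith25} and a converse theorem at the prime $2$, by OpenAI \cite{OA} and by Burungale and Tian \cite{BT}. The argument in \cite{BT} rests on Kato's Euler system over $\Q$. Certain newforms of small level are treated in \cite{Eta}.

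The result closest to ours is due to Kriz and Nordentoft \cite[Theorem 1.2]{KN}, who also prove a version for newforms over $\Q$ of any even weight.

\begin{theorem}\label{KN}
Let $E_1,\dots,E_r$ be elliptic curves over $\Q$ with $L(E_i,1)\neq0$ for all $i$. Suppose that all the numbers $\#E_i(\F_\ell)$ are odd for a positive proportion of primes $\ell$. Then, for some $\alpha>0$, there are $\gg X(\log X)^{\alpha-1}$ quadratic characters $\chi$ of conductor at most $X$ with $L(E_i,\chi,1)\neq0$ for all $i$.
\end{theorem}

This theorem needs one simultaneously non-vanishing twist to start from. We show that the hypothesis of oddness already forces such a twist to exist, over every totally real field.

For each newform $f$ fix an isomorphism $\mathbb{C}\cong\overline{\Q}_2$, which may depend on $f$. We call a Hecke eigenvalue $a_f(\fp)$ \emph{odd} if it is a $2$-adic unit. A prime is \emph{good} if it is coprime to $2$ and to the levels of the forms under discussion. Our main result is as follows.

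\begin{theorem}\label{Main}
Let $f_1,\dots,f_r$ be newforms of root number $1$ over a totally real field $K$. Suppose that $a_{f_1}(\mathfrak l),\dots,a_{f_r}(\mathfrak l)$ are all odd for some good prime $\mathfrak l$. Let $S$ be a finite set of places of $K$. Then, for large $X$, there are $\gg X/\log X$ quadratic characters $\chi$ of $K$, trivial at the places of $S$ and with conductor of norm at most $X$, for which the product \eqref{prod} is non-zero.
\end{theorem}

The hypothesis always holds if the mod $2$ representations of the $f_i$ have non-solvable images. Indeed, these images are then simple groups $\SL_2(\F_{2^e})$, their joint image is a direct product of such groups, and one can take a Frobenius element of odd order $>1$ in every factor. It also holds for any collection of quadratic twists of a single form $f$ with an odd eigenvalue at a good prime. If this $f$ has root number $1$, induction gives multiquadratic extensions of $K$ of arbitrarily large degree all of whose non-trivial characters satisfy $L(\frac12,f\otimes\chi)\neq0$.

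We prove a more general statement, in which the forms are defined over extensions of $K$.

\begin{theorem}\label{Rel}
Let $K_1,\dots,K_r$ be totally real finite extensions of $K$, and let $f_i$ be a newform of root number $1$ over $K_i$. Among the good primes of $K$ that split completely in all of $K_1,\dots,K_r$, suppose that
\begin{enumerate}
\item[\rm(i)] there is one above which all Hecke eigenvalues of all the $f_i$ are odd;
\item[\rm(ii)] for each $i$, there is one above which exactly one prime of $K_i$ has an odd eigenvalue for $f_i$.
\end{enumerate}
Then the conclusion of Theorem \ref{Main} holds for the product
$$\prod_{i=1}^rL\bigl(\tfrac12,f_i\otimes(\chi\circ\Nm_{K_i/K})\bigr).$$
\end{theorem}

If all $K_i=K$, then (ii) follows from (i), and we recover Theorem \ref{Main}. If $K=\Q$ and $r=1$, we get non-vanishing quadratic twists of $L$-functions of arbitrarily large degree over $\Q$. For example, let $E:y^2=P(x)$ be a modular elliptic curve of root number $1$ over a totally real field $F$ of degree $n$. Suppose that the Galois group of the product of the $n$ conjugates of the cubic $P$, over the Galois closure of $F$, contains $A_3^n$. Then $L(E^{(d)}/F,1)\neq0$ for infinitely many squarefree $d\in\mathbb{Z}$.

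Let us describe the argument. In \S\ref{s3} we attach to each $f_i$ coefficients $c_i(\fa)$ of half-integral weight, which detect non-vanishing. As in \cite{OS}, the residue of $c_i(\fp)$ modulo $2$ depends only on the Frobenius element of $\fp$. This alone is not enough, since the residues for two forms may be supported on disjoint sets of primes.

In \S\ref{s4} we therefore consider $2^m$ twists at once. We choose $d_1,\dots,d_m\in K$ so that
$$v\longmapsto c_i(d_1^{v_1}\cdots d_m^{v_m}\fp),\qquad v\in\F_2^m,$$
is an integral linear combination of characters of $\F_2^m$. Its reduction $x_i$ still depends only on the Frobenius element. But it now lies in the large ring $\F[\varepsilon_1,\dots,\varepsilon_m]/(\varepsilon_1^2,\dots,\varepsilon_m^2)$, where $\F$ is a finite field of characteristic $2$.

The main step is to show that $x_i$ varies a great deal in this ring. The Hecke relation of half-integral weight forces every square in the relevant Hecke algebra to be a constant. In \S\ref{s5} we deduce that the image of the Galois group contains many scalars. In \S\ref{s6} we use them to show that $x_i$ vanishes on a given $n$-dimensional subspace of $\F_2^m$ with probability doubly exponentially small in $n$. In \S\ref{s7} this lets us treat the forms one at a time, each time moving inside a subspace on which the earlier forms do not vanish.

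Cubes of twists, and commutators that govern them, are central to Smith's work on Selmer groups \cite{Smith17}. Group rings interpolating twists appear in \cite{KN,BT}. The study of coefficients modulo $p$ through generalized matrix algebras and the Lie algebra of the image is due to Bella\"iche \cite{Bell}. We use these ideas, but no Selmer groups, Euler systems or modular symbols.

We expect Theorem \ref{Main} to hold without the hypothesis on $\mathfrak l$, but we do not prove this. In particular, our argument does not cover forms with no odd eigenvalue at good primes, such as those attached to elliptic curves with a rational point of order $2$.

\section{Auxiliary Results}

The first three statements are used in \S\S\ref{s3}--\ref{s4}. Let $F$ be a totally real field with ring of integers $\fo$, adele ring $\A$ and absolute Galois group $G_F$. We write $\chi_\xi$ for the character of $F(\sqrt\xi)/F$, and identify Hecke characters of finite order with characters of $G_F$.

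Let $S$ be a finite set of primes containing the divisors of $2$ and of the different. Call $\xi\in F^\times$ \emph{admissible} if it is totally positive and is the square of a unit in $F_\fp$ for all $\fp\in S$. Let $\II$ be the group of ideals $\xi\mathfrak m^2$, with $\xi$ admissible and $\mathfrak m$ a fractional ideal prime to $S$. Let $F^{(2)}$ be the compositum of the quadratic extensions of $F$ unramified at the finite primes outside $S$. By class field theory, an ideal prime to $S$ lies in $\II$ if and only if its Artin symbol in $F^{(2)}/F$ is trivial.

Only finitely many square classes of $F^\times$ have even valuation everywhere. Hence all sufficiently large $S$ have the following property, which we assume from now on:
\begin{equation}\label{Sel}
\begin{gathered}
\text{an element of $F^\times$ that has even valuation at every prime}\\
\text{and is a square at the primes of $S$ is a square in $F$.}
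\end{gathered}
\end{equation}
Then $\chi_\fa=\chi_\xi$ is well defined for $\fa=\xi\mathfrak m^2\in\II$.

Let $\psi$ be the standard character of $\A/F$, equal to $e^{2\pi ix}$ at the real places, and let $\psi_\xi(x)=\psi(\xi x)$. Put
$$\mathbf n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \mathbf m(y)=\diag(y,y^{-1}),\qquad \mathbf a(y)=\diag(y,1).$$
For a holomorphic automorphic form $\varphi$ of parallel weight $\kappa$ on $\SL_2(\A)$, or on its double cover $\mathrm{Mp}_2(\A)$, the associated holomorphic function is
$$\varphi[z]=\Bigl(\prod_{w\mid\infty}\operatorname{Im}z_w\Bigr)^{-\kappa/2}\varphi\bigl(\mathbf n(\operatorname{Re}z)\,\mathbf m(\sqrt{\operatorname{Im}z})\bigr).$$
We write $q^\xi=e^{2\pi i\operatorname{Tr}(\xi z)}$.

For a finite idele $y$, let $M(y)$ be right translation by the standard lift of $\mathbf m(y)$, divided by the Weil factor with which that lift acts in the Weil representation. Then $M$ is a representation of the finite ideles on genuine functions. The standard theta function $\vartheta$ is fixed by $M(u)$ for $u\in\hat\fo^\times$ and by $\SL_2(\fo_\fp)$ for $\fp\notin S$. For every genuine $\varphi$ we have
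\begin{equation}\label{theta}
\begin{gathered}
(M(y)\vartheta)[z]=|y|^{1/2}\sum_{x\in F,\ xy\in\hat\fo}q^{x^2},\\
M(y)\varphi\cdot M(y)\vartheta=\chi_{-1}(y)\,(\varphi\vartheta)(\,\cdot\,\mathbf m(y)).
\end{gathered}
\end{equation}

\begin{theorem}[Waldspurger]\label{Wald}
Let $f$ be a newform over $F$ of weight $2k$ and root number $1$. There is an irreducible genuine cuspidal representation $\tilde\pi$ of $\mathrm{Mp}_2(\A)$ such that the following holds whenever $S$ contains the divisors of the level of $f$.
\begin{enumerate}
\item[\rm(a)] At the real places $\tilde\pi$ is the holomorphic discrete series of weight $k+\frac12$. It is unramified at the primes outside $S$.
\item[\rm(b)] For admissible $\xi$, the $\psi_\xi$-th Fourier coefficient is non-zero on $\tilde\pi$ if and only if $L(\frac12,f\otimes\chi_\xi)\neq0$. This happens for at least one admissible $\xi$.
\item[\rm(c)] Let $\fp\notin S$, let $\varpi$ be a uniformizer, and let $\varphi_\fp\in\tilde\pi_\fp$ be spherical. If $\xi\in\fo_\fp^\times$ and $\mathcal W$ is a $\psi_\xi$-Whittaker functional on $\tilde\pi_\fp$, then
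$$\Nm\fp^{\,k+1/2}\,\mathcal W(M(\varpi)\varphi_\fp)=\Bigl(a_f(\fp)-\Bigl(\frac\xi\fp\Bigr)\Nm\fp^{\,k-1}\Bigr)\mathcal W(\varphi_\fp).$$
\end{enumerate}
\end{theorem}

Here $\tilde\pi$ is the tensor product of the local $\psi$-theta lifts of the representation generated by $f$; see \cite{W80,W91}. The last assertion of (b) is \cite[Th\'eor\`eme 4]{W91}, and is also proved in \cite{FH}. Part (c) is the usual Hecke relation of half-integral weight \cite{Sh87,BFH2}.

\begin{theorem}\label{Gal}
The Fourier coefficients of a Hilbert cusp form of parallel integral weight on a congruence subgroup generate a finitely generated subgroup of $\mathbb C$. If $h$ is a newform of any weight $\kappa\geq2$, with central character $\eta$ of finite order, there is a continuous representation $\rho_h$ of $G_F$ of dimension two over a finite extension of $\Q_2$. It is unramified at the good primes $\fp$, where
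$$\tr\rho_h(\mathrm{Frob}_\fp)=a_h(\fp),\qquad\det\rho_h(\mathrm{Frob}_\fp)=\eta(\fp)\Nm\fp^{\,\kappa-1}.$$
\end{theorem}

For the first assertion see \cite{Sh78,Rap}, and for the second \cite{Car,Tay}.

\begin{lemma}\label{Ext}
Let $S'\supset S$ be finite and let $\eta$ be a Hecke character of finite order. Let $\Psi$ be a holomorphic cusp form on $\SL_2(\A)$ of parallel weight $\kappa\geq2$, fixed by $\SL_2(\fo_\fp)$ for $\fp\notin S'$. Suppose that
$$\Psi(g\,\mathbf m(u))=\eta(u)^{-1}\Psi(g)\qquad\bigl(u\in\hat\fo^\times\times\{\pm1\}^{[F:\Q]}\bigr).$$
For a finite idele $y$ write
$$\Psi(\,\cdot\,\mathbf m(y))[z]=\eta(y)^{-1}|y|^\kappa\sum_\xi b(\xi,y)q^\xi .$$
Then there are finitely many newforms $h$ of weight $\kappa$, character $\eta$ and level supported in $S'$, and constants $w_h$, such that for integral ideals $\fa$ prime to $S'$
$$\sum_hw_ha_h(\fa)=\begin{cases}b(\xi,y),&\text{if $\fa=\xi y^2\fo$ with $\xi$ admissible},\\0,&\text{if $\fa\notin\II$}.\end{cases}$$
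\end{lemma}

\begin{proof}
Let $U\subset\hat\fo^\times$ consist of the units that are squares at $S$. For $\gamma\in\GL_2(F)$, $x\in\A^\times$, $g\in\SL_2(\A)$ and $u\in U$ set
$$\tilde\Psi(\gamma\,x\,g\,\mathbf a(u))=\eta(x)\Psi(g).$$
These products form the open subgroup of matrices with determinant in $F^\times\A^{\times2}U$. Put $\tilde\Psi=0$ outside it.

To see that this is well defined, suppose that $\gamma xg\,\mathbf a(u)=g'\mathbf a(u')$. By \eqref{Sel}, $\det\gamma=b^2$ with $b\in F^\times$. Then $(bx)^2=u'/u$, so $bx\in\hat\fo^\times\times\{\pm1\}^{[F:\Q]}$ and $g'=(\gamma/b)\,g\,\mathbf m(bx)^{-1}$. Hence $\Psi(g')=\eta(x)\Psi(g)$.

Thus $\tilde\Psi$ is a holomorphic cusp form on $\GL_2(\A)$ of weight $\kappa$ and character $\eta$. It is fixed by $\mathbf a(U)$ and by $\GL_2(\fo_\fp)$ for $\fp\notin S'$. Take an idele that generates $\fa$ and equals $1$ at $S'$. Decomposing $\tilde\Psi$ into irreducible constituents shows that its normalized Whittaker coefficient at this idele has the form $\sum w_ha_h(\fa)$. If $\fa\notin\II$, the idele lies outside $F^\times\A^{\times2}U$ and the coefficient is zero. Otherwise it lies in $\xi y^2U$, and the coefficient is $b(\xi,y)$ because $\mathbf a(y^2)=y\,\mathbf m(y)$.
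\end{proof}

The next two lemmas are used in \S\ref{s7}. Let $\OO$ be the ring of integers of a finite extension of $\Q_2$, with maximal ideal $\lambda$ and residue field $\F$. Normalize the valuation by $\ord2=1$. Put
$$V=\F_2^m,\qquad\Delta=\Hom(V,\{\pm1\}),\qquad R=\F[\Delta].$$
We regard $\OO[\Delta]$ as a ring of functions on $V$. For a subspace $W\subset V$ let $R_W=\F[\Hom(W,\{\pm1\})]$, and let $x\mapsto x|_W$ be the homomorphism $R\to R_W$ given by restricting characters.

\begin{lemma}\label{Point}
Let $\Theta\in\OO[\Delta]$ have reduction $x\in R$, and suppose that $x|_W\neq0$. Then every coset $v+W$ contains a point at which $\ord\Theta\leq\dim W$.
\end{lemma}

\begin{proof}
Since $s(v)\equiv1\pmod\lambda$ for $s\in\Delta$, the function $w\mapsto\Theta(v+w)$ is a combination of characters of $W$ with reduction $x|_W$. One of its coefficients is therefore a unit. Each coefficient has the form $2^{-\dim W}\sum_{w\in W}\pm\Theta(v+w)$.
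\end{proof}

\begin{lemma}\label{Flat}
For each integer $a\geq0$ there is an integer $C(a)$, depending only on $a$ and $\OO$, with the following property. Let $\Theta\in\OO[\Delta]$, $v\in V$ and $n\geq1$, and let $V'\subset V$ be a subspace with $\dim V'\geq C(a)n^{a+1}$. Then $\Theta$ is constant modulo $2^{a+1}$ on $v+W$ for some $n$-dimensional subspace $W\subset V'$.
\end{lemma}

\begin{proof}
In coordinates $y_j\in\{0,1\}$ on any coset of a subspace, a character has the form $\pm\prod_{j\in J}(1-2y_j)$. So on any coset $\Theta$ is congruent modulo $2^{a+1}$ to a multilinear polynomial of degree at most $a$. Such a polynomial is determined by its values at the points with at most $a$ non-zero coordinates.

Suppose that $w_1,\dots,w_j\in V'$ are independent, $0\leq j<n$, and that $\Theta$ is constant modulo $2^{a+1}$ on $v+\langle w_1,\dots,w_j\rangle$. It suffices to find $w\in V'$ outside their span with
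$$\Theta(v+u+w)\equiv\Theta(v)\pmod{2^{a+1}}$$
for every sum $u$ of at most $a$ of the $w_l$. In a $\mathbb Z_2$-basis of $\OO$, this is a system of at most $[\OO:\mathbb Z_2]n^a$ congruences $Q(w)\equiv0\pmod{2^{a+1}}$. Each $Q$ is an integer polynomial of degree at most $a$, and $w=0$ is a solution.

By Lucas's theorem, $2^{a+1}\mid Q$ if and only if $\binom{Q-1}{2^{a+1}-1}$ is odd. The product of these binomial coefficients is integer-valued on the cube, so its multilinear form has integer coefficients. Hence the set of solutions is the support of a non-zero multilinear polynomial over $\F_2$ of degree at most $e=[\OO:\mathbb Z_2]\,a2^{a+1}n^a$. Such a support has at least $2^{\dim V'-e}$ elements. This exceeds $2^j$ once $\dim V'\geq e+n$.
\end{proof}

\section{Construction of the coefficients $c(\fa)$}\label{s3}

\begin{lemma}\label{Coef}
Let $f$ be a newform over $F$ of weight $2k$ and root number $1$. There is a Hecke character $\omega$ of $2$-power order with the following property. For every sufficiently large $S$ there is a non-zero function $c$ on the integral ideals of $F$, with values in a finitely generated subgroup of $\mathbb C$, such that:
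\begin{enumerate}
\item[\rm(a)] If $c(\fa)\neq0$, then $\fa\in\II$ and $L(\frac12,f\otimes\chi_\fa)\neq0$.
\item[\rm(b)] If $\fa\in\II$, $\fp\notin S$ and $\fp\nmid\fa$, then
$$c(\fa\fp^2)=\omega(\fp)\bigl(a_f(\fp)-\chi_\fa(\fp)\Nm\fp^{\,k-1}\bigr)c(\fa).$$
\item[\rm(c)] Let $S'\supset S$ be finite, and let $\fa,\fb$ run over the integral ideals prime to $S'$. There are integers $e(\fa,\fb)$, almost all zero for each $\fa$, with the following property. For every admissible $d\in\fo$ whose prime factors lie in $S'$, the function
$$\fa\longmapsto c(d\fa)+2\sum_\fb e(\fa,\fb)\,c(d\fb)$$
is a finite linear combination of functions $a_h(\fa)$, where the $h$ are newforms of weight $k+1$, character $\omega\chi_{-d}$ and level supported in $S'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde\pi$ be as in Theorem \ref{Wald}. The centre $\mu_2(\A)$ of $\SL_2(\A)$ acts on the products $\varphi\vartheta$, $\varphi\in\tilde\pi$, by a character that is trivial on the global element $-1$. Since $F$ is totally real, the identity component of $\A^\times/F^\times$ is torsion-free \cite[Ch.~IX]{AT}. So $\mu_2(\A)/\{\pm1\}$ embeds in the profinite group of components, and our character extends to a Hecke character of finite order. Passing to an odd power, we may assume that its order is a power of $2$. Write it as $\omega\chi_{-1}$. By \eqref{theta}, the operator $M(-1)$ at a prime $\fp$ acts on $\tilde\pi$ by $\omega_\fp(-1)$. We assume that $S$ contains the divisors of the level of $f$ and of the conductor of $\omega$.

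Fix an admissible $\xi_0$ with $L(\frac12,f\otimes\chi_{\xi_0})\neq0$. The $\psi_{\xi_0}$-th coefficient on $\tilde\pi$ is a product of non-zero local Whittaker functionals $\mathcal W_w$. We choose a pure tensor $\varphi\in\tilde\pi$ as follows. At the real places take the vectors of lowest weight, and outside $S$ the spherical vectors. By irreducibility and the Iwasawa decomposition, their Whittaker functions do not vanish identically on the diagonal torus.

For a compact open set $Y\subset F_\fp$, let $P_Y$ be the combination of translations by $\mathbf n(F_\fp)$ that multiplies every $\psi_\xi$-Whittaker functional by $1_Y(\xi)$. For $\fp\in S$ take $\varphi'_\fp$ with $\mathcal W_\fp(\varphi'_\fp)\neq0$, and put
$$\varphi_\fp=\int_{\fo_\fp^\times}\omega_\fp(u)M(u)P_Y\varphi'_\fp\,du,\qquad Y=\xi_0(1+\fp^j),$$
with $j$ large. Only the $u$ with $u^2\in1+\fp^j$ contribute to $\mathcal W_\fp(\varphi_\fp)$. These $u$ are close to $\pm1$, so $\mathcal W_\fp(\varphi_\fp)\neq0$. We now have $M(u)\varphi=\omega(u)^{-1}\varphi$ for all $u\in\hat\fo^\times$.

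Define $c(\xi,y)$ by
$$(M(y)\varphi)[z]=\omega(y)^{-1}|y|^{k+1/2}\sum_\xi c(\xi,y)q^\xi .$$
These numbers are not all zero, and they depend on $y$ only through the ideal $y\fo$. They vanish unless $\xi$ is totally positive and $\xi y^2$ is integral and the square of a unit at each prime of $S$. By \eqref{theta},
\begin{equation}\label{mult}
(\omega\chi_{-1})(y)\,|y|^{-k-1}(\varphi\vartheta)(\,\cdot\,\mathbf m(y))[z]=\sum_\xi c(\xi,y)q^\xi\sum_{xy\in\hat\fo}q^{x^2}.
\end{equation}
For $b\in F^\times$, the substitution $(y,z)\mapsto(by,b^2z)$ preserves the left-hand side and the last factor. Hence $c(\xi b^2,y)=c(\xi,by)$. By \eqref{Sel} we may therefore put $c(\fa)=c(\xi,y)$ if $\fa=\xi y^2\fo$ with $\xi$ admissible, and $c(\fa)=0$ if $\fa\notin\II$.

The last factor in \eqref{mult} is an invertible power series over $\mathbb Z$, and it suffices to take one $y$ in each ideal class. So the values of $c$ lie in a finitely generated group, by Theorem \ref{Gal}. Parts (a) and (b) follow from parts (b) and (c) of Theorem \ref{Wald}.

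It remains to prove (c). Conjugation by $\mathbf a(d)$ lifts to an automorphism of $\mathrm{Mp}_2(\A)$ that preserves $\SL_2(F)$. It multiplies the lift of $\mathbf m(y)$ by the Hilbert symbol $(d,y)=\chi_d(y)$. Put
$$\varphi_d(g)=\Nm(d)^{(2k+1)/4}\,\varphi\bigl(\mathbf a(d)^{-1}g\,\mathbf a(d)\,\mathbf m(d_\infty^{-1/2})\bigr).$$
This is a holomorphic cusp form of weight $k+\frac12$, spherical outside $S'$. It satisfies $M(u)\varphi_d=(\omega\chi_d)(u)^{-1}\varphi_d$ for $u\in\hat\fo^\times$, and
$$(M(y)\varphi_d)[z]=(\omega\chi_d)(y)^{-1}|y|^{k+1/2}\sum_\xi c(d\xi,y)q^\xi .$$
Apply $P_{\fo_\fp^\times}$ at each $\fp\in S'\setminus S$; these operators commute with the $M(u)$. Then multiply by $\vartheta$. The result satisfies the hypotheses of Lemma \ref{Ext} with $\kappa=k+1$ and $\eta=\omega\chi_{-d}$, and its coefficients are
$$b(\xi,y)=\sum_x c\bigl(d(\xi-x^2),y\bigr).$$
Here $x\in F$ runs over the elements such that $xy\in\hat\fo$, the number $\xi-x^2$ is totally positive and a square at $S$, and the ideal $\fb=(\xi-x^2)y^2\fo$ is prime to $S'$. This finite set does not depend on $d$, and the corresponding term is $c(d\fb)$. For $\fa=\xi y^2\fo$ with $\xi$ admissible, the term $x=0$ is $c(d\fa)$, and the other terms occur in equal pairs $\pm x$. For $\fa\notin\II$ we take $e(\fa,\fb)=0$. This gives (c).
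\end{proof}

\section{Transformation of the coefficients $c(d_v\fa)$}\label{s4}

From now on we work under the hypotheses of Theorem \ref{Rel}. Let $L$ be the Galois closure of $K_1\cdots K_r$ over $K$, and put $a_i(g)=\tr\rho_{f_i}(g)$ for $g\in G_{K_i}$. If an unramified prime of $K$ has Frobenius element $g\in G_L$, then the primes of $K_i$ above it have Frobenius elements $\tau g\tau^{-1}$, where $\tau\in G_{K_i}\backslash G_K$.

The residual eigenvalues of an element do not change when it is replaced by its prime-to-$2$ part. So (i) and (ii) give elements $\sigma,\sigma_1,\dots,\sigma_r\in G_L$, of odd order in every finite quotient, such that for $\tau\in G_K$
\begin{equation}\label{sig}
\begin{gathered}
a_i(\tau\sigma\tau^{-1})\ \text{is always a unit},\\
a_i(\tau\sigma_i\tau^{-1})\ \text{is a unit if and only if}\ \tau\in G_{K_i}.
\end{gathered}
\end{equation}

Our characters will be trivial at the real places, so we take $S$ to be a set of primes. Enlarge it so that it contains the primes ramified in $L$, satisfies the requirements of \S2 for $K$, and Lemma \ref{Coef} applies to each $f_i$ with the set of primes above $S$. We obtain $c_i$ and $\omega_i$, which we view as $\overline\Q_2$-valued. Rescale $c_i$ so that its values are integral and one of them is a unit. Choose $\OO$ to contain the values of all $a_i$, $c_i$ and $\omega_i$, and also roots of unity $\alpha_i$ of odd order with
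$$\alpha_i^2+\alpha_i^{-2}\equiv a_i(\sigma_i)\pmod\lambda .$$
By \eqref{sig}, $\alpha_i\neq1$. Finally, let $L'$ be the Galois closure over $K$ of the compositum of the fields $K_i^{(2)}$ and the fields cut out by the semisimplified reductions of the $\rho_{f_i}$. It is a finite extension, unramified at the primes outside $S$. Put $N=G_{L'}$.

Let $d_1,\dots,d_m$ be admissible integers of $K$ that generate pairwise coprime squarefree proper ideals. For $v\in V=\F_2^m$ put $d_v=\prod_{v_j=1}d_j$. For an integral ideal $\fa$ of $K_i$, define a function on $V$ by
$$\bc_i(\fa)(v)=c_i(d_v\fa).$$
Let $S'$ be the union of $S$ and the prime divisors of $d_1\cdots d_m$. We call $d_1,\dots,d_m$ a \emph{chain} if $\bc_i(\fa)\in\OO[\Delta]$ for all $i$ and all $\fa$ prime to $S'$. The empty sequence is a chain.

Fix a chain and an index $i$. We put $F=K_i$ and usually omit $i$ from the notation. Define $\delta:G_K\to\Delta$ by $\delta(g)(v)=\chi_{d_v}(g)$. By Lemma \ref{Coef}(c), for each $v\in V$ there are a finite set $H_v$ of newforms of weight $k+1$ and character $\omega\chi_{-d_v}$, and constants $w_h$, such that
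\begin{equation}\label{sum}
\sum_{h\in H_v}w_ha_h(\fa)=\bc(\fa)(v)+2\sum_\fb e(\fa,\fb)\,\bc(\fb)(v).
\end{equation}
The ring $\prod_v\prod_{h\in H_v}\overline\Q_2$ is an $\OO[\Delta]$-algebra through evaluation at $v$. Let $\T$ be its $\OO[\Delta]$-subalgebra generated by the elements
$$t(g)=(\tr\rho_h(g))_h,\qquad g\in G_F .$$
It is finite over $\OO$. By Theorem \ref{Gal}, $(\det\rho_h(g))_h$ is the product of $\omega(g)\delta(g)$ and a unit of $\mathbb Z_2$. In particular, $T_\fa=(a_h(\fa))_h$ lies in $\T$ for $\fa$ prime to $S'$. Define an $\OO[\Delta]$-linear map $\Phi$ on $\T$ by
$$\Phi(x)(v)=\sum_{h\in H_v}w_hx_h .$$

\begin{lemma}\label{Hecke}
We have $\Phi(\T)\subset\OO[\Delta]$ and
\begin{equation}\label{cong}
\Phi(T_\fa)\equiv\bc(\fa)\pmod{2\OO[\Delta]}.
\end{equation}
Moreover, if $\fJ$ is the ideal of all $x\in\T$ with $\Phi(x\T)\subset2\OO[\Delta]$, then
\begin{equation}\label{square}
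t(g)^2\equiv\omega(g)a(g)\pmod\fJ\qquad(g\in G_F).
\end{equation}
\end{lemma}

\begin{proof}
The congruence \eqref{cong} follows from \eqref{sum}. By Chebotarev's theorem, every product $t(g_1)\cdots t(g_l)$ is a limit of elements $T_\fa$ with $\fa$ squarefree and prime to any given finite set. These $T_\fa$ therefore span $\T$ over $\OO[\Delta]$, and so $\Phi(\T)\subset\OO[\Delta]$.

Let $g=\mathrm{Frob}_\fp$, and let $\fa$ be prime to $\fp$, both being prime to $S'$. We have $T_{\fp^2}\equiv t(g)^2-\omega(g)\delta(g)\pmod{2\T}$. On the other hand, Lemma \ref{Coef}(b) gives
$$\bc(\fa\fp^2)\equiv\omega(g)\bigl(a(g)-\delta(g)\bigr)\bc(\fa)\pmod{2\OO[\Delta]},$$
both sides being zero if $\fa\notin\II$. Hence $\Phi\bigl((t(g)^2-\omega(g)a(g))T_\fa\bigr)\in2\OO[\Delta]$. This proves \eqref{square} for Frobenius elements, and the general case follows by continuity.
\end{proof}

\begin{lemma}\label{Chain}
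There are chains of every length.
\end{lemma}

\begin{proof}
Let $d_1,\dots,d_m$ be a chain. By \eqref{sig} and \eqref{square}, the elements $t(\tau\sigma\tau^{-1})$ are units in the finite ring $\T/\fJ$, for each $i$. Fix a narrow ray class group of $K$, with modulus supported in $S$, whose trivial class consists of ideals with admissible generators. Let $l$ be a common multiple of its order and of the orders of the $r$ groups $(\T/\fJ)^\times$.

Choose $l$ distinct primes of $K$ outside $S'$ whose Frobenius elements are sufficiently close to $\sigma$. Their product has an admissible generator $d$, and
$$T_{(d)}\equiv\prod_{\tau\in G_F\backslash G_K}t(\tau\sigma\tau^{-1})^l\equiv1\pmod\fJ$$
for each $i$. By \eqref{cong}, $\bc(d\fa)\equiv\bc(\fa)\pmod{2\OO[\Delta]}$ for all $\fa$ prime to $S'$ and $d$. The function attached to the sequence $d_1,\dots,d_m,d$ is
$$\bc(\fa)+\bigl(1-(-1)^{v_{m+1}}\bigr)\frac{\bc(d\fa)-\bc(\fa)}2 .$$
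It is an integral combination of characters, so this sequence is a chain.
\end{proof}

Put $A=\T/(\fJ+\lambda\T)$. Then $\Phi$ induces an $R$-linear map $A\to R$, which we still call $\Phi$. This map is non-zero. Indeed, for the empty chain this follows from \eqref{cong} and the normalization of $c$. The proof of Lemma \ref{Hecke} then shows that
\begin{equation}\label{unit}
c(\fa)\ \text{is a unit for some squarefree $\fa$ prime to any given finite set},
\end{equation}
and this gives the claim for every chain.

The $\F$-algebra $A$ is generated by $\Delta$ and the $t(g)$. Since $\omega\equiv1\pmod\lambda$, the square of $t(g)$ in $A$ is the residue of $a(g)$. As $A$ has characteristic $2$, we conclude that
\begin{equation}\label{key}
x^2\in\F\qquad\text{for all }x\in A .
\end{equation}
In particular, $A$ is a local ring with residue field $\F$.

For $g\in\sigma N$ put
$$u(g)=\prod_{\tau\in G_F\backslash G_K}t(\tau g\tau^{-1})\in A,\qquad x_i(g)=\Phi(u(g))\in R .$$
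These functions are locally constant, and $u(g)$ is a unit by \eqref{sig} and the choice of $N$. If a prime $\fp\notin S'$ of $K$ has a Frobenius element $g\in\sigma N$, then by \eqref{cong}
\begin{equation}\label{frob}
\bc_i(\fp\,\fo_{K_i})\bmod\lambda=x_i(g).
\end{equation}

\section{Scalars in the image of the Galois group}\label{s5}

We keep the chain and the index $i$ fixed, and write $\alpha=\alpha_i$. Let $\T'$ be the local factor of $\T$ that maps onto $A$, and consider the forms $h$ belonging to it. For each of them, $\rho_h$ has residual determinant $1$, and the square of its residual trace is the residue of $a$. The matrices $\rho_h(\tau\sigma_i\tau^{-1})$ have finite odd order. So in suitable bases
\begin{equation}\label{diagonal}
\rho_h(\sigma_i)=\diag(\alpha,\alpha^{-1}),\qquad\rho_h(\tau\sigma_i\tau^{-1})=1\quad(\tau\in G_K,\ \tau\notin G_F).
\end{equation}
Since $\alpha-\alpha^{-1}$ is a unit, the $\T'$-algebra generated by the matrices $(\rho_h(g))_h$ contains the two diagonal idempotents. The diagonal entries of its elements are then traces, so they lie in $\T'$. Tensoring this algebra with $A$, we obtain a finite ring and a continuous homomorphism
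$$\mathcal E=\begin{pmatrix}A&B\\C&A\end{pmatrix},\qquad\rho:G_F\to\mathcal E^\times,\qquad\rho(g)=\begin{pmatrix}g_{11}&g_{12}\\g_{21}&g_{22}\end{pmatrix}.$$
Here $B$ and $C$ are $A$-modules with a product $B\times C\to A$. The usual formulas for products, inverses and determinants of matrices remain valid in $\mathcal E$. We have $\tr\rho=t$ and $\det\rho=\delta$.

Put
$$N_i=\{\nu\in N:\ \rho(\tau\nu\tau^{-1})=1\ \text{for all}\ \tau\in G_K,\ \tau\notin G_F\}.$$
This is a normal subgroup of $G_F$. By \eqref{diagonal}, it contains the commutator of $\sigma_i$ with any element of $N$.

\begin{lemma}\label{Scalars}
There is a subset $\mathcal B\subset A$ with the following properties.
\begin{enumerate}
\item[\rm(a)] For all $\beta\in\mathcal B$, $s\in\Delta$ and $\mu\in\F_2[\Delta]$, the scalar $1+(1+s)\mu\beta$ lies in $\rho(N_i)$.
\item[\rm(b)] The $R$-subalgebra $A'$ generated by $\mathcal B$ contains $t(g)$ whenever $g$ is a product of squares in $G_F$.
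\end{enumerate}
\end{lemma}

\begin{proof}
We first find diagonal elements. For $\nu\in N$, both $t(\nu)$ and $\delta(\nu)-1$ are nilpotent. By the Cayley--Hamilton identity, $\rho(\nu)-1$ is nilpotent. Thus $\rho(N)$ is a $2$-group, normalized by the element $\rho(\sigma_i)$ of odd order. By the standard theorem on coprime action, $\rho(N)$ is the product of $[\rho(N),\rho(\sigma_i)]$ and the centralizer of $\rho(\sigma_i)$ in $\rho(N)$. This centralizer consists of diagonal matrices.

For $v\neq0$ the field $K(\sqrt{d_v})$ is ramified at a prime outside $S$, so it is not contained in $L'$. Hence $\delta(N)=\Delta$. It follows that for every $s\in\Delta$ there is $\gamma_s\in N$ such that $\rho(\gamma_s)$ is diagonal with determinant $s$. Its first entry $z$ has $2$-power order, so $z^2=1$ by \eqref{key}. Therefore
\begin{equation}\label{gamma}
\rho(\gamma_s)=z\diag(1,s).
\end{equation}

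Fix $s$ and put $\varepsilon=1+s$, so that $\varepsilon^2=0$. The set
$$\mathfrak g=\{X\in\mathcal E:\ 1+\varepsilon X\in\rho(N_i)\}$$
is an additive group, stable under conjugation by $\rho(G_F)$. For $g\in G_F$ put
$$P(g)=\delta(g)g_{11}g_{12}\in B,\qquad Q(g)=\delta(g)g_{21}g_{22}\in C .$$
With $E=\diag(0,1)$, formula \eqref{gamma} reads $\rho(\gamma_s)=z(1+\varepsilon E)$. Hence
\begin{align*}
\rho(\gamma_sg\gamma_s^{-1}g^{-1})&=1+\varepsilon\bigl(E+\rho(g)E\rho(g)^{-1}\bigr)\\
&=1+\varepsilon\begin{pmatrix}\delta(g)g_{12}g_{21}&P(g)\\Q(g)&\delta(g)g_{12}g_{21}\end{pmatrix}.
\end{align*}
The element $\gamma_sg\gamma_s^{-1}g^{-1}$ lies in $N$, so its commutator with $\sigma_i$ lies in $N_i$. Let $\zeta\in\F$ be the residue of $\alpha^2$. Conjugating further by $\sigma_i^j$, we find that
$$X_j(g)=\begin{pmatrix}0&\zeta^j(1+\zeta)P(g)\\\zeta^{-j}(1+\zeta^{-1})Q(g)&0\end{pmatrix}\in\mathfrak g\qquad(j=0,1).$$
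By \eqref{gamma}, conjugation by $\gamma_{s'}$ multiplies this matrix by $s'$. So $\mu X_j(g)\in\mathfrak g$ for all $\mu\in\F_2[\Delta]$.

For $g'\in G_F$, both diagonal entries of $\rho(g')^{-1}X_j(g)\rho(g')$ are equal to
$$\beta_j(g,g')=\zeta^j(1+\zeta)P(g)Q(g')+\zeta^{-j}(1+\zeta^{-1})P(g')Q(g).$$
The order of $\zeta$ is odd and greater than $1$. Therefore the sum of the conjugates of a matrix under the group $\langle\rho(\sigma_i)\rangle$ is its diagonal part. Hence the scalar $\mu\beta_j(g,g')$ lies in $\mathfrak g$. Let $\mathcal B$ be the set of all $\beta_j(g,g')$ with $j=0,1$. It does not depend on $s$, and (a) holds.

We turn to (b). Since $\zeta\neq\zeta^{-1}$, the product $P(g)Q(g')$ is an $\F$-linear combination of $\beta_0(g,g')$ and $\beta_1(g,g')$. So it lies in $A'$, and
$$\mathcal E'=\begin{pmatrix}A'&\sum_gA'P(g)\\\sum_gA'Q(g)&A'\end{pmatrix}$$
is a subring of $\mathcal E$. From $g_{11}g_{22}=\delta(g)+g_{12}g_{21}$ we get
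$$P(g)Q(g)=\delta(g)g_{12}g_{21}+(g_{12}g_{21})^2 .$$
By \eqref{key}, this shows that $g_{12}g_{21}\in A'$. Using \eqref{key} once more, we see that
$$\rho(g)^2=\begin{pmatrix}g_{11}^2+g_{12}g_{21}&\delta(g)\bigl(P(g)+P(g^{-1})\bigr)\\\delta(g)\bigl(Q(g)+Q(g^{-1})\bigr)&g_{22}^2+g_{12}g_{21}\end{pmatrix}\in\mathcal E'.$$
Every product of squares therefore has its image in $\mathcal E'$ and its trace in $A'$.
\end{proof}

\section{Estimation of the measure of the exceptional set}\label{s6}

We give the coset $\sigma N$ the probability measure that is invariant under $N$.

\begin{lemma}\label{Rare}
There is an integer $D\geq1$, independent of the chain and of its length, with the following property. Let $W\subset V$ be a subspace whose dimension $n$ is a positive multiple of $D$. Then for each $i$
$$\operatorname{meas}\{g\in\sigma N:\ x_i(g)|_W=0\}\leq D\cdot2^{-2^{n/D-D-1}}.$$
\end{lemma}

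\begin{proof}
Let $\Phi_0:A\to\F$ be the composite of $\Phi$ with the augmentation $R\to\F$. Let $A_0$ be the quotient of $A$ by the ideal $\{x:\Phi_0(xA)=0\}$. The group $\Delta$ maps to $1$ in $A_0$. Thus $A_0$, together with the map $t:G_F\to A_0$, is determined by the numbers $\Phi_0(t(g_1)\cdots t(g_l))$. At Frobenius elements of distinct primes $\fp_1,\dots,\fp_l$ outside $S'$, such a number is the residue of $c(\fp_1\cdots\fp_l)$. By density, $A_0$ and $t:G_F\to A_0$ are the same as for the empty chain. In particular, this map factors through the Galois group of the maximal extension unramified at the primes outside $S$. Let $D$ be the maximum of $\dim_\F A_0$ over $i$.

Let $A_0'$ be the image of $A'$ in $A_0$. In the Galois group just mentioned, the products of squares are dense in the subgroup fixing $F^{(2)}$. Hence, by Lemma \ref{Scalars}(b),
\begin{equation}\label{inA}
t(g)\in A_0'\qquad\text{for all $g\in G_F$ acting trivially on $F^{(2)}$}.
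\end{equation}

We claim that $\Phi_0(A_0')\neq0$. By \eqref{unit}, $\Phi_0(t(g_1)\cdots t(g_l))\neq0$ for the Frobenius elements of some primes whose product lies in $\II$. So $g_1\cdots g_l$ acts trivially on $F^{(2)}$. In $A_0$ we have the identity $t(g)t(g')=t(gg')+t(gg'^{-1})$. If $l\geq1$, it expresses $t(g_1)\cdots t(g_l)$ as a sum of terms $t(g_1g_2^{\pm1}\cdots g_l^{\pm1})$, which lie in $A_0'$ by \eqref{inA}. If $l=0$, the product is $1$. This proves the claim.

Let $g\in\sigma N$. All conjugates $\tau g\tau^{-1}$ act trivially on $F^{(2)}$, because $\sigma$ has odd order in finite quotients and $F^{(2)}\subset L'$. So the image of $u(g)$ lies in the finite ring $A_0'$, and is a unit there. Choose $\beta_1,\dots,\beta_D\in\mathcal B$, possibly with repetitions, whose images generate the $\F$-algebra $A_0'$. By \eqref{key}, the products $\beta_J=\prod_{j\in J}\beta_j$ span $A_0'$. Hence for each $g\in\sigma N$ there is $J\subset\{1,\dots,D\}$ with
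\begin{equation}\label{J}
\Phi_0(u(g)\beta_J)\neq0 .
\end{equation}

Write $n=Dn'$. Choose $s_{jl}\in\Delta$, for $1\leq j\leq D$ and $1\leq l\leq n'$, whose restrictions form a basis of $\Hom(W,\{\pm1\})$. Put $\varepsilon_{jl}=1+s_{jl}$. Then $R_W$ is the polynomial ring in the $\varepsilon_{jl}$ modulo their squares. The space
$$Y_j=\varepsilon_{j1}\,\F_2[\varepsilon_{j2},\dots,\varepsilon_{jn'}]\subset\F_2[\Delta]$$
has $2^{2^{n'-1}}$ elements. A product of non-zero elements taken from distinct $Y_j$ is non-zero in $R_W$, since the factors involve disjoint sets of variables.

By Lemma \ref{Scalars}(a), for each $\mathbf y=(y_1,\dots,y_D)\in\prod_jY_j$ there is $\nu_{\mathbf y}\in N_i$ such that $\rho(\nu_{\mathbf y})$ is the scalar $\prod_j(1+y_j\beta_j)$. The definition of $N_i$ gives
\begin{equation}\label{poly}
x_i(g\nu_{\mathbf y})=\Phi\Bigl(u(g)\prod_{j=1}^D(1+y_j\beta_j)\Bigr).
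\end{equation}
Fix $g$, take $J$ as in \eqref{J}, and fix the $y_j$ with $j\notin J$. Since $\Phi$ is $R$-linear, \eqref{poly} is a multilinear polynomial over $R$ in the remaining variables. The coefficient of $\prod_{j\in J}y_j$ has augmentation \eqref{J}, so it is a unit.

Let $p$ be the proportion of $(y_j)_{j\in J}$ at which this polynomial vanishes in $R_W$. If $J$ is empty, then $p=0$. Otherwise choose $y_j,y_j'\in Y_j$ uniformly and independently for $j\in J$. By $|J|$ applications of the Cauchy--Schwarz inequality, the polynomial vanishes in $R_W$ at all points of $\prod_{j\in J}\{y_j,y_j'\}$ with probability at least $p^{2^{|J|}}$. In that event, summing over the $2^{|J|}$ choices gives $\prod_{j\in J}(y_j+y_j')=0$ in $R_W$. Then $y_j=y_j'$ for some $j$. Therefore
$$p^{2^{|J|}}\leq D\cdot2^{-2^{n'-1}},\qquad\text{and so}\qquad p\leq D\cdot2^{-2^{n'-D-1}}.$$
The last bound holds for every $g$ and for all values of the fixed variables. We average over $g$ and use the invariance of the measure under $g\mapsto g\nu_{\mathbf y}$. This gives the required estimate.
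\end{proof}

\section{Completion of the proof}\label{s7}

We choose positive multiples $n_1,\dots,n_r$ of $D$ in turn. Given $n_1,\dots,n_{i-1}$, put
$$b_i=n_1+\dots+n_{i-1},\qquad m_i=C(b_i)\,n_i^{b_i+1},$$
where $C$ is as in Lemma \ref{Flat}. Since $m_i$ grows only polynomially in $n_i$, we can take $n_i$ so large that
\begin{equation}\label{choice}
2^{m_in_i}\cdot D\cdot2^{-2^{n_i/D-D-1}}\leq\frac1{2r}.
\end{equation}
These choices do not depend on a chain, because $D$ and $\OO$ do not. By Lemma \ref{Chain} there is a chain of length $m=\max_im_i$. Fix subspaces $V_i\subset V$ of dimension $m_i$.

Let $\Omega$ be the set of $g\in\sigma N$ such that $x_i(g)|_W\neq0$ for every $i$ and every $n_i$-dimensional subspace $W\subset V_i$. For each $i$ there are at most $2^{m_in_i}$ such subspaces. By Lemma \ref{Rare} and \eqref{choice}, the open set $\Omega$ has measure at least $1/2$. By Chebotarev's theorem, a positive proportion of the primes $\fp\notin S'$ of $K$ have a Frobenius element in $\Omega$.

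Fix such a prime and put $\Theta_i=\bc_i(\fp\,\fo_{K_i})\in\OO[\Delta]$. We show by induction that for each $0\leq i\leq r$ there is $v\in V$ with
\begin{equation}\label{ind}
\ord\bigl(\Theta_1(v)\cdots\Theta_i(v)\bigr)\leq n_1+\dots+n_i .
\end{equation}
For $i=0$ any $v$ will do. Suppose that $v$ satisfies \eqref{ind} for $i-1$. By Lemma \ref{Flat}, there is an $n_i$-dimensional subspace $W\subset V_i$ such that $\Theta_1\cdots\Theta_{i-1}$ is constant modulo $2^{b_i+1}$ on $v+W$. So this product has valuation at most $b_i$ on the whole coset. By \eqref{frob}, the definition of $\Omega$ and Lemma \ref{Point}, the coset contains a point at which $\ord\Theta_i\leq n_i$. This point satisfies \eqref{ind} for $i$.

Taking $i=r$, we obtain $v\in V$ such that $c_i(d_v\fp\,\fo_{K_i})\neq0$ for all $i$. The elements of $\sigma N$ act trivially on $K^{(2)}$, so $\fp=\xi\mathfrak m^2$ with an admissible $\xi\in K$. Let $\chi$ be the character of $K(\sqrt{d_v\xi})/K$. It is trivial at the real places and at the primes of $S$, and its conductor is $d_v\fp$. By Lemma \ref{Coef}(a),
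$$L\bigl(\tfrac12,f_i\otimes(\chi\circ\Nm_{K_i/K})\bigr)\neq0\qquad(1\leq i\leq r).$$
Different primes $\fp$ give different characters. If $\Nm\fp\leq X/\Nm(d_1\cdots d_m)$, the conductor of $\chi$ has norm at most $X$, and there are $\gg X/\log X$ such primes in our set. This proves Theorem \ref{Rel}, and with it Theorem \ref{Main}.

\end{document}
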